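\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,url}

\newcommand\R{{\mathbf{R}}}
\newcommand\Z{{\mathbf{Z}}}
\newcommand\T{{\mathbf{T}}}
\renewcommand\P{{\mathbf{P}}}
\newcommand\E{{\mathbf{E}}}
\newcommand\ep{\epsilon}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[Sharp thresholds for progressions in subset sums]{Sharp thresholds for progressions in subset sums and a problem of Erd\H{o}s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a set $A$ of positive integers, let $\Sigma(A)$ be the set of sums of its finite subsets. Szemer\'edi and Vu proved that, for a large constant $C$, the set $\Sigma(A)$ contains an arithmetic progression of length $N$ if $A$ has $C\sqrt N$ elements up to $N$, and an infinite progression if this holds for all large $N$.

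We find the best constant in both statements. In the finite problem, for large $N$, $\sqrt{6N}$ elements suffice and $\sqrt{6N}-2$ do not, and the nearly extremal sets are stable. In the infinite problem, $\sqrt{2N}-O(1)$ elements suffice, and $O(1)$ cannot be replaced by any function tending to infinity. This settles the sharp form of a conjecture of Erd\H{o}s.
\end{abstract}

\maketitle

\section{Introduction}

Given a subset $A$ of an additive group, we define its set of \emph{subset sums} as
$$\Sigma(A):=\Big\{\sum_{a\in B}a:\ B\subset A,\ |B|<\infty\Big\}.$$
For a set $A$ of positive integers, let $\ell(A)$ be the number of terms in a longest arithmetic progression in $\Sigma(A)$, and let $A(N):=|A\cap[1,N]|$. We call $A$ \emph{subcomplete} if $\Sigma(A)$ contains an infinite arithmetic progression.

In the early 1960s Erd\H{o}s \cite{E} asked how dense $A$ must be for its subset sums to cover all large integers, apart from congruence obstructions. He conjectured that the answer is of order $\sqrt N$. Folkman \cite{Fo} showed that $A(N)\ge N^{1/2+\ep}$ implies subcompleteness. Hegyv\'ari \cite{H} and \L uczak and Schoen \cite{LS} lowered this to $C\sqrt{N\log N}$.

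The corresponding finite problem is to bound $\ell(A)$ from below for $A\subset[1,N]$ of a given size (see Erd\H{o}s and S\'ark\"ozy \cite{ES}). Freiman \cite{Fr} and S\'ark\"ozy \cite{Sa} obtained $\ell(A)\gg |A|^2$ when $|A|\ge C\sqrt{N\log N}$. The logarithm was then removed from both problems.

\begin{theorem}[Szemer\'edi--Vu's theorem, \cite{SV1,SV2}]\label{thm:SV}
There is a constant $C$ with the following properties. If $A\subset[1,N]$ and $|A|\ge C\sqrt N$, then $\ell(A)\ge N$. If $A(N)\ge C\sqrt N$ for all large $N$, then $A$ is subcomplete.
\end{theorem}

See also Chen \cite{Ch} for the infinite problem. Conlon, Fox and Pham \cite{CFP1,CFP2} later made the progression homogeneous and proved a general structure theorem for subset sums.

All of these results lose a large constant factor. An example of Erd\H{o}s shows that the constant in the infinite problem is at least $\sqrt2$. The sharp form of his conjecture asserts that $A(N)\ge\sqrt{2N}$ is already enough (see \cite{EG} and \cite[Problem 344]{Bl}). As far as we know, this has remained open, and so has the value of the best constant in the finite problem.

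We answer both questions. For finite sets we locate the threshold up to an additive error of $2$.

\begin{theorem}[Finite sets]\label{thm:finite}
Let $N$ be sufficiently large. If $A\subset[1,N]$ and
$$|A|\ge\sqrt{6N},$$
then $\ell(A)\ge N$. For every $n\le\sqrt{6N}-2$ there is a set $A\subset[1,N]$ of size $n$ with $\ell(A)<N$.
\end{theorem}

The example consists of an interval at each end of $[1,N]$, the upper one twice as long as the lower one. Every nearly extremal set has a similar shape.

\begin{theorem}[Stability theorem]\label{thm:stable}
Let $N\to\infty$, and let $A\subset[1,N]$ satisfy $n:=|A|=(1+o(1))\sqrt{6N}$ and $\ell(A)<N$. Put $m:=\lfloor n/3\rfloor$. Then there are coprime positive integers $q=o(n)$ and $K=(1-o(1))N$ such that $A$ differs in $o(n)$ elements from
$$\{qi:\ 1\le i\le m\}\cup\{K+qi:\ |i|\le m\}.$$
\end{theorem}

Progressions of length proportional to $N$ appear earlier. We can also locate the point at which $\ell(A)$ is forced to jump.

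\begin{theorem}[The jump]\label{thm:jump}
Fix $0<\ep<1$ and let $N$ be sufficiently large. If $A\subset[1,N]$ and $|A|\ge(2+\ep)\sqrt N$, then $\ell(A)\gg_\ep N$. There is a set $A\subset[1,N]$ with $|A|\ge(2-\ep)\sqrt N$ and $\ell(A)=O_\ep(N^{3/4})$.
\end{theorem}

For infinite sets we prove the conjectured bound with an optimal error term.

\begin{theorem}[Infinite sets]\label{thm:infinite}
Let $A$ be a set of positive integers such that, for some constant $C$ and all $N$,
$$A(N)\ge\sqrt{2N}-C.$$
Then $A$ is subcomplete. For every function $\omega(N)\to\infty$ there is a set which is not subcomplete and satisfies $A(N)\ge\sqrt{2N}-\omega(N)$ for all large $N$.
\end{theorem}

Our approach is taken from Nguyen's proof of stability in the Erd\H{o}s--Moser problem \cite{Ng}. He extracts structure from the level sets of $\sum_v\|\theta v\|^2$, a tool going back to Hal\'asz \cite{Ha}. He then discards a few elements to make the set irreducible, so that only the central peak of the characteristic function survives. The sharp constant comes from minimizing a moment over distinct integers, and the discarded elements are treated last.

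In our problem some secondary peaks cannot be removed by discarding elements. We turn each such peak into a new coordinate. This describes most of $\Sigma(A)$ by the lattice points of a zonotope, with no loss of a constant factor and without Freiman's theorem. Zonotopes and the removal of a few elements to stabilize a lattice also appear in \cite{CFP2,PZ}. The obstruction we arrive at, $\sum\|\theta a\|\le1+o(1)$, is familiar from the analogous problem modulo a prime \cite{DF,NSV}.

The finite theorems are proved in two steps. Section \ref{sec:structure} gives the description of $\Sigma(A)$, and Section \ref{sec:finite} solves the resulting extremal problem. The examples are in Section \ref{sec:examples}. In Section \ref{sec:infinite} we prove Theorem \ref{thm:infinite}. The description handles sets of positive upper density, which is where the constant $\sqrt2$ matters. For sets of density zero we adapt an argument of Bergelson and Simmons \cite{BS}.

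\section{Preliminary setting}

We write $e(t):=\exp(2\pi\sqrt{-1}\,t)$ and $\T:=\R/\Z$. The distance from $t$ to the nearest integer is $\|t\|$. The sum of the elements of a finite set $B$ is $\sigma(B)$. When an interval is said to lie in a set of integers, we refer to its integer points. The parameter $n$ is always large.

{\it Zonotopes.} Let $V\subset\Z^r$ be a finite set spanning $\R^r$. Define the norm
\begin{equation}\label{eqn:norm}
|x|_V:=\min\Big\{\max_{v\in V}|c_v|:\ x=\sum_{v\in V}c_vv,\ c_v\in\R\Big\}
=\max_{\phi\ne0}\frac{|\phi\cdot x|}{\sum_{v\in V}|\phi\cdot v|}.
\end{equation}
The two expressions agree by duality. The convex hull of $\Sigma(V)$ is the ball of radius $1/2$ about $\sigma(V)/2$.

\begin{definition}
The set $V$ is \emph{$\tau$-full} if $\Sigma(V)$ contains every $x\in\Z^r$ with $|x-\sigma(V)/2|_V\le 1/2-\tau$.
\end{definition}

\begin{lemma}\label{lem:project}
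Let $V$ be $\tau$-full and let $k\in\Z^r$ be primitive. Suppose that the map $\Z^r\to\Z^r/\Z k\cong\Z^{r-1}$ is injective on $V$. Then the image $V'$ of $V$ is $(\tau+|k|_V/2)$-full.
\end{lemma}

\begin{proof}
Let $x'=\sum(1/2+c_v)v'$ be a lattice point with all $|c_v|\le1/2-\tau-|k|_V/2$. The fiber over $x'$ is a line through $y:=\sum(1/2+c_v)v$, and consecutive lattice points on it differ by $k$. So it contains a lattice point $y+tk$ with $|t|\le1/2$. This point lies in $\Sigma(V)$.
\end{proof}

{\it Fourier analysis and level sets.} Put
$$S_L(V):=\Big\{\theta\in\T^r:\ \sum_{v\in V}\|\theta\cdot v\|^2\le L\Big\}.$$
A set with no secondary peaks is full. The proof is the usual local limit argument with biased coins.

\begin{lemma}\label{lem:full}
Suppose that $S_1(V)$ has measure at least $n^{-3}$. Suppose also that every point of $S_{\log^3n}(V)$ has a representative $\theta\in\R^r$ with $|\theta\cdot v|\le n^{-1/5}$ for all $v\in V$. Then $V$ is $(1/\log n)$-full.
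\end{lemma}

\begin{proof}
Let $x=\sum p_vv\in\Z^r$, where $1/\log n\le p_v\le1-1/\log n$. Take independent $\xi_v\in\{0,1\}$ with means $p_v$. Then
$$\P\Big(\sum\xi_vv=x\Big)=\int_{\T^r}f(\theta)\,d\theta,\qquad f(\theta):=e(-\theta\cdot x)\prod_v\E\, e(\xi_v\,\theta\cdot v).$$
We have $|\E\, e(\xi_vt)|^2=1-4p_v(1-p_v)\sin^2\pi t\le\exp(-8\|t\|^2/\log n)$. Hence $|f|\le\exp(-4\log^2n)$ outside $S_{\log^3n}(V)$.

Inside this level set, use the given representative and put $t_v:=\theta\cdot v$. Then $\sum t_v^2\le\log^3n$ and $\sum|t_v|^3=o(1)$, so
$$f(\theta)=\prod_v\E\, e\big(t_v(\xi_v-p_v)\big)=\exp\Big(-2\pi^2\sum_vp_v(1-p_v)t_v^2+o(1)\Big).$$
The real part is positive, and it is at least $e^{-6}$ on $S_1(V)$. The probability is therefore at least $e^{-6}n^{-3}-\exp(-4\log^2n)>0$.
\end{proof}

{\it Intervals.} Let $B$ be a finite set of positive integers, let $X\ge0$ be an integer, and let $b\notin B$ satisfy $1\le b\le\sigma(B)-2X+1$. Since $\Sigma(B\cup\{b\})=\Sigma(B)+\{0,b\}$,
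\begin{equation}\label{eqn:extend}
[X,\sigma(B)-X]\subset\Sigma(B)\ \Longrightarrow\ [X,\sigma(B)+b-X]\subset\Sigma(B\cup\{b\}).
\end{equation}
The next lemma is proved in Appendix \ref{app:dense}.

\begin{lemma}\label{lem:dense}
Let $t\ge1$ and $m\ge21t$ be integers. If $B\subset[1,m]$ and $|B|\ge m-t$, then $[5t,\sigma(B)-5t]\subset\Sigma(B)$.
\end{lemma}

\section{A description of the subset sums of large sets}\label{sec:structure}

In this section we show that almost all of $A$ is the projection of a full set of rank at most two. We write $v_1$ for the first coordinate of $v$.

\begin{theorem}[Description of subset sums]\label{thm:structure}
Let $A\subset[1,n^2]$ have $n$ elements. There are $r\in\{1,2\}$, a positive integer $d$ and a set $V\subset\Z^r$ spanning $\R^r$ with the following properties:
\begin{itemize}
\item the map $v\mapsto dv_1$ is an injection from $V$ into $A$, and $|V|=n-O(n^{9/10})$;
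\item $V$ is $(2/\log n)$-full;
\item every point of $\R^r$ is within $O(n^{-9/10})$ of $\Z^r$ in the norm $|\cdot|_V$;
\item $\sum_{v\in V}v_1\ge n^{1+4r/5}$.
\end{itemize}
\end{theorem}

\begin{proof}
Put $D:=n^{9/10}$, $L:=\log^3n$ and $\eta:=1/100$. A \emph{model} of rank $r$, where $1\le r\le6$, consists of
\begin{itemize}
\item a set $W\subset\Z^r$ and a homomorphism $\pi:\Z^r\to\Z$ mapping $W$ injectively into $A$;
\item a positive definite quadratic form $Q$ on $\R^r$ such that
\begin{align}
Q(\theta)&\ge\sum_{v\in W}(\theta\cdot v)^2&&\text{for all }\theta\in\R^r,\label{eqn:Q1}\\
Q(s)&\ge n^{3\eta}&&\text{for all }s\in\Z^r\setminus\{0\}.\label{eqn:Q2}
\end{align}
\end{itemize}
The \emph{cost} of the model is
$$\Phi:=\log_n\det Q+\eta\,\frac{n-|W|}{D}-\eta r.$$
The set $A$ itself, with $Q(\theta)=n^5\theta^2$, is a model of cost less than $5$. By \eqref{eqn:Q2} and Minkowski's bound \eqref{eqn:mink}, every model has $\det Q\ge1$, so the cost is bounded below. Fix a model whose cost is within $1/\log n$ of the infimum. It satisfies
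\begin{equation}\label{eqn:basic}
n-|W|=O(D),\qquad \det Q\le n^{5.1}.
\end{equation}

\emph{Subspaces.} We claim that every proper subspace of $\R^r$ misses more than $D$ points of $W$. Otherwise, let $j\ge1$ be largest such that some rational subspace of codimension $j$ misses at most $jD$ points. By \eqref{eqn:basic} we have $j<r$. After a change of basis of $\Z^r$, the subspace is $\R^{r-j}\times\{0\}$. Let $W'$ be the part of $W$ in it, restrict $\pi$, and put
$$Q'(\theta'):=\min_{\theta''\in\R^j}Q(\theta',\theta'').$$
Then \eqref{eqn:Q1} holds for $W'$ and $Q'$. By the maximality of $j$, each nonzero $s\in\Z^{r-j}$ has $s\cdot v\ne0$ for more than $D$ points of $W'$. So $Q'(s)\ge D$, and we have a model. By the Schur complement formula and \eqref{eqn:mink},
$$\det Q=\det Q'\cdot\det\big(Q|_{\{0\}\times\R^j}\big)\gg n^{3\eta j}\det Q'.$$
The cost has dropped by at least $3\eta j-\eta j-\eta j-o(1)$, which is impossible. This proves the claim.

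It follows from \eqref{eqn:Q1} that
\begin{equation}\label{eqn:thick}
Q(s)\ge D\qquad\text{for all }s\in\Z^r\setminus\{0\}.
\end{equation}
Thus $\det Q\gg D^r$, and \eqref{eqn:basic} gives $r\le5$.

\emph{Outliers.} Let $Q^{-1}$ be the form with the inverse matrix, so that $|\theta\cdot v|^2\le Q(\theta)Q^{-1}(v)$. Taking traces in \eqref{eqn:Q1} gives $\sum_{v\in W}Q^{-1}(v)\le r$. Hence the set
$$V:=\{v\in W:\ Q^{-1}(v)\le n^{-1/2}\}$$
omits at most $5\sqrt n$ points of $W$.

\emph{Structure of the level set.} Let $\theta\in\R^r$ represent a point of $S_L(V)$, and let $y(v)$ be an integer nearest to $\theta\cdot v$. Consider
$$\widetilde V:=\{(v,y(v)):v\in V\}\subset\Z^{r+1},\qquad \widetilde Q(s,u):=2Q(s+u\theta)+2Lu^2,$$
with the homomorphism $(x,y)\mapsto\pi(x)$. Condition \eqref{eqn:Q1} holds because
$$s\cdot v+uy(v)=(s+u\theta)\cdot v+u\,(y(v)-\theta\cdot v).$$
Also $\det\widetilde Q=2^{r+1}L\det Q$. If this were a model, its cost would be $\Phi-\eta+o(1)$. So \eqref{eqn:Q2} fails, and there is a primitive vector $(s,u)\in\Z^{r+1}$ with $\widetilde Q(s,u)<n^{3\eta}$. Here $u\ne0$ by \eqref{eqn:thick}, and $u^2\le n^{3\eta}$.

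Suppose that $|u|\ge2$. The integer $s\cdot v+uy(v)$ vanishes for all but $n^{3\eta}$ points of $V$. Therefore all but $O(\sqrt n)$ points of $W$ lie in
$$\Lambda:=\{x\in\Z^r:\ s\cdot x\equiv0\pmod u\},$$
a sublattice of index $|u|$. Write $\Lambda=M\Z^r$ for an integer matrix $M$. Consider the set $M^{-1}(W\cap\Lambda)$, the map $\pi\circ M$ and the form $Q'(\phi):=Q((M^{T})^{-1}\phi)$. They satisfy \eqref{eqn:Q1}. Since $uM^{-1}$ is an integer matrix, \eqref{eqn:thick} shows that $Q'\ge D/u^2\ge n^{3\eta}$ on nonzero integer vectors. So this is a model, and $\det Q'=\det Q/u^2$. The cost has dropped by at least $(\log4-o(1))/\log n$, which is again impossible.

Thus $u=\pm1$. The representative $\theta+us$ has $Q(\theta+us)\le n^{3\eta}$, and so
$$|(\theta+us)\cdot v|\le n^{3\eta/2-1/4}\le n^{-1/5}\qquad\text{for all }v\in V.$$
By \eqref{eqn:Q1} and \eqref{eqn:thick}, the ellipsoid $\{Q\le1\}$ embeds in $S_1(V)$. Its volume is $\gg(\det Q)^{-1/2}$, and hence at least $n^{-3}$. Lemma \ref{lem:full} now shows that $V$ is $(1/\log n)$-full. Moreover,
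\begin{equation}\label{eqn:span}
\text{every proper subspace misses at least $D/2$ points of $V$.}
\end{equation}

\emph{Lowering the rank.} From now on we do not need $Q$. Among vectors with $\sum_v|\phi\cdot v|=1$, choose $\phi_1,\dots,\phi_r$ of largest absolute determinant. By Cramer's rule, every such vector has coordinates in $[-1,1]$ in this basis. By \eqref{eqn:norm} we get $|v|_V\le\sum_i|\phi_i\cdot v|$, and so $\sum_v|v|_V\le r$.

It follows that $V_0:=\{v\in V:|v|_V\le4r/D\}$ omits at most $D/4$ points of $V$. By \eqref{eqn:span} it spans $\R^r$. Rounding coordinates in a basis taken from $V_0$ gives the third property of the theorem.

Choose $w_1,\dots,w_r\in V_0$ of largest absolute determinant. Every point of $V_0$ has coordinates in $[-1,1]$ in this basis. Hence the lattice points
$$v+3(l_1w_1+\dots+l_rw_r),\qquad v\in V_0,\quad l_i\in\Z\cap[0,n^{4/5}],$$
are distinct. There are at least $n^{1+4r/5}/2$ of them, and each has norm $O(n^{-1/10})$.

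Write $\pi(\Z^r)=d\Z$ with $d\ge1$. Under $\pi$ these points go to multiples of $d$ of absolute value $O(n^{-1/10})\sum_v\pi(v)$. If $\sum_v\pi(v)/d<n^{1+4r/5}$, two of them have the same image. Then $\ker\pi$ contains a primitive vector $k$ with $|k|_V=O(n^{-1/10})$, and we pass to $\Z^r/\Z k$. The map $\pi$ descends to the quotient and is still injective on the image of $V$. Property \eqref{eqn:span} is inherited. By Lemma \ref{lem:project}, the fullness parameter grows by $O(n^{-1/10})$.

We repeat this step until $\sum_v\pi(v)/d\ge n^{1+4r/5}$, which takes at most four projections. Since $\sum_v\pi(v)\le n^3$, the final rank is at most $2$. It remains to choose a basis in which $\pi(x)=dx_1$.
\end{proof}

\section{The extremal sets}\label{sec:examples}

Before applying Theorem \ref{thm:structure}, we give the three examples. They show which obstructions the proofs have to meet.

{\it The example for Theorem \ref{thm:finite}.} By passing to subsets, it is enough to treat $n=\lfloor\sqrt{6N}\rfloor-2$. Let $u$ be the integer nearest to $n/3$, and put $w:=n-u$, $U:=u(u+1)/2$ and
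$$A:=[1,u]\cup[N-w+1,N].$$
For large $N$,
\begin{equation}\label{eqn:example}
U+\frac{(w+1)^2}{4}=\frac{(n+3/2)^2}{6}+\frac34\Big(u-\frac n3\Big)^2-\frac18\le N-3.
\end{equation}
The sums using exactly $j$ elements of the upper interval lie in $[\alpha_j,\beta_j]$, where
$$\alpha_j:=j(N-w)+\frac{j(j+1)}2,\qquad\beta_j:=jN-\frac{j(j-1)}2+U.$$
We have $\beta_j-\alpha_j=j(w-j)+U\le N-3$ and $\beta_{j+1}-\beta_j\le N$. By \eqref{eqn:example}, the gap after the $j$th interval contains
$$\alpha_{j+1}-\beta_j-1=N-U-(j+1)(w-j)\ge3+\Big(j-\frac{w-1}2\Big)^2$$
integers.

Suppose that a progression in $\Sigma(A)$ has $N$ terms and difference $d$, and that it crosses $l$ gaps. Then $d(N-1)\le lN+N-3$. Since $l\le w<N$, this gives $l\ge1$ and $d\le l+1$. But one of the $l$ gaps contains at least $3+(l-1)^2/4\ge l+1$ integers, so the progression cannot cross it. Hence $\ell(A)<N$.

{\it The example for Theorem \ref{thm:jump}.} Let $A$ consist of the $n:=\lceil(2-\ep)\sqrt N\rceil$ integers $a\in[1,N]$ with the smallest values of $\|a\sqrt2\|$. Apply \eqref{eqn:count} with a convergent of $\sqrt2$ whose denominator has order $N^{3/4}$. This gives
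$$\sum_{a\in A}\|a\sqrt2\|=(1+o(1))\frac{n^2}{4N}\le1-\frac\ep2.$$
So $\sqrt2\cdot\Sigma(A)$ avoids an open arc of $\T$ of length $\ep/2$.

Take a progression in $\Sigma(A)$ with $\ell$ terms and difference $d$. By Dirichlet's theorem there is a positive integer $t=O_\ep(1)$ with $\|td\sqrt2\|\le\ep/3$. Steps of this size cannot cross the arc, so $(\ell/t-1)\|td\sqrt2\|\le1$. As $\|td\sqrt2\|\gg1/(td)$, we obtain $\ell=O_\ep(d)$. Together with $(\ell-1)d\le nN$, this yields $\ell=O_\ep(N^{3/4})$.

{\it The example for Theorem \ref{thm:infinite}.} We follow the idea of Erd\H{o}s's example. Let $x_1:=1$. Given $x_j$, choose $y_j>x_j$ such that $\omega(N)\ge x_j$ for all $N\ge y_j$, and put $x_{j+1}:=\lceil(y_j+1)^2/2\rceil$. Let $A:=\bigcup_j[x_j,y_j]$.

No subset sum lies strictly between $y_j(y_j+1)/2$ and $x_{j+1}$. These gaps are unbounded, so $A$ is not subcomplete. For $y_j\le N<x_{j+1}$ we have
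$$A(N)\ge y_j+1-x_j\ge\sqrt{2N}-x_j.$$
The bound $A(N)\ge\sqrt{2N}-x_j$ persists for $x_{j+1}\le N\le y_{j+1}$, where $A(N)$ grows by one at each step. Thus $A(N)\ge\sqrt{2N}-\omega(N)$ for all $N\ge y_1$.

\section{Proofs of Theorems \ref{thm:finite}, \ref{thm:stable} and \ref{thm:jump}}\label{sec:finite}

We first record what Theorem \ref{thm:structure} says about a set without long progressions.

\begin{lemma}\label{lem:narrow}
Let $A\subset[1,N]$ have size $n\ge\sqrt N$, and suppose that $\ell(A)\le n^2/3$. Take $r,d,V$ from Theorem \ref{thm:structure}. Then $r=2$, and there is a reduced fraction $\theta=b/K$ with $1\le K\le N/d$ such that
\begin{equation}\label{eqn:narrow}
\sum_{v\in V}|\theta v_1-v_2|\le1+o(1).
\end{equation}
Furthermore, every $z\in\Z^2$ with $z_1\ne0$ satisfies
\begin{equation}\label{eqn:line}
\frac1{|z|_V}\le(1+o(1))(\ell(A)+1).
\end{equation}
\end{lemma}

\begin{proof}
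Put $\tau:=2/\log n$. If $r=1$, then $V$ consists of $(1-o(1))n$ distinct positive integers, and $\Sigma(V)\supset[\tau\sigma(V),(1-\tau)\sigma(V)]$. This gives $\ell(A)\ge(1/2-o(1))n^2$. So $r=2$.

Let $k:=(0,1)$. If $|k|_V\le1-3\tau$, then by Lemma \ref{lem:project} the set of first coordinates is $(1/2-\tau/2)$-full. This gives $\ell(A)\ge\tau n^{13/5}-1$, which is too large. Hence $|k|_V>1-3\tau$. By \eqref{eqn:norm},
$$\frac1{|k|_V}=\min_{\theta\in\R}\sum_{v\in V}|\theta v_1-v_2|.$$
The function on the right is convex and piecewise linear, so its minimum is attained at one of the points $v_2/v_1$. This proves \eqref{eqn:narrow}.

Finally, choose a lattice point $x$ within distance $\tau$ of $\sigma(V)/2$. Then $x+lz\in\Sigma(V)$ for all integers $l$ with $|l|\le(1/2-2\tau)/|z|_V$. Taking first coordinates and multiplying by $d$ gives \eqref{eqn:line}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
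We may assume that $|A|=\lceil(2+\ep)\sqrt N\rceil$ and $\ell(A)\le N$, so that Lemma \ref{lem:narrow} applies. Let $C=C(\ep)$ be large. By Dirichlet's theorem there are coprime $p,q$ with $1\le q\le N/C$ and $|q\theta-p|\le C/N$.

\noindent{\bf Case 1}: $q>C\sqrt N$. By \eqref{eqn:count}, for $Y\le N^{-1/2}$ at most $2NY+O(\sqrt N/C)$ points of $V$ have $\|\theta v_1\|\le Y$. Therefore
$$\sum_{v\in V}\|\theta v_1\|\ge\int_0^{N^{-1/2}}\Big(|V|-2NY-O(\sqrt N/C)\Big)dY=1+\ep-O(1/C)-o(1).$$
This contradicts \eqref{eqn:narrow}.

\noindent{\bf Case 2}: $q\le C\sqrt N$. Since $|pv_1-qv_2|\le q|\theta v_1-v_2|+C$, we have
$$\sum_{v\in V}|pv_1-qv_2|\le2C\sqrt N+C|V|\le2C|V|.$$
So half of $V$ lies on at most $8C+1$ lines parallel to $z:=(q,p)$. One of these lines contains $2t$ points of $V$, where $t\gg\sqrt N/C$. The sum of the last $t$ of them minus the sum of the first $t$ equals $lz$ for some $l\ge t^2$. Thus $|z|_V\le t^{-2}$, and \eqref{eqn:line} gives $\ell(A)\gg N/C^2$.
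\end{proof}

The constant $6$ comes from the following count. If $u$ positive integers take each value at most $h$ times, then their sum is at least
\begin{equation}\label{eqn:moment}
\sum_{l=1}^u\Big\lceil\frac lh\Big\rceil\ge\frac{u^2}{2h}+\frac u2.
\end{equation}
Indeed, equality holds when $h$ divides $u$. Between two such values of $u$, the left side is linear and the right side is convex.

\begin{proof}[Proof of Theorem \ref{thm:stable}]
Apply Lemma \ref{lem:narrow} and put $i(v):=bv_1-Kv_2$. Then
\begin{equation}\label{eqn:isum}
\sum_{v\in V}|i(v)|\le(1+o(1))K.
\end{equation}
Since $b$ is coprime to $K$, the value of $|i(v)|$ determines $\|v_1/K\|$. The function $a\mapsto\|a/K\|$ is injective on each interval $[lK/2,(l+1)K/2]$, $l\in\Z$. As the $v_1$ are distinct elements of $[1,N]$, each value of $|i(v)|$ occurs at most $h:=\lceil2N/K\rceil$ times.

\emph{The size of $K$.} Let $n_0$ be the number of points with $i(v)=0$, and let $u:=|V|-n_0$. These $n_0$ points are distinct positive multiples of $(K,b)$. Hence $n_0\le N/K\le h/2$, and $1/|(K,b)|_V\ge n_0^2/2$. By \eqref{eqn:line},
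\begin{equation}\label{eqn:n0}
n_0^2\le(2+o(1))N.
\end{equation}
By \eqref{eqn:moment}, \eqref{eqn:isum} and the bound $hK\le2N+K$,
\begin{equation}\label{eqn:six}
(6-o(1))N\le(u+n_0)^2\le u^2+hu+n_0^2\le(1+o(1))(4N+2K)+n_0^2.
\end{equation}

Suppose that $K\le N^{2/3}$. Then \eqref{eqn:n0} and \eqref{eqn:six} give $n_0=(1+o(1))\sqrt{2N}$. By \eqref{eqn:isum} we have $u\le(1+o(1))K\le(1+o(1))N/n_0$. Thus $(u+n_0)^2\le(9/2+o(1))N$, a contradiction.

So $K>N^{2/3}$, and therefore $n_0^2=o(N)$. Now \eqref{eqn:six} forces $K=(1-o(1))N$. In particular $d=1$ and $h\le3$.

\emph{The shape of $A$.} Let $\nu(l)\le3$ be the number of points with $|i(v)|=l$. We have $|V|=(3+o(1))m$ and $K=(3/2+o(1))m^2$, so \eqref{eqn:isum} gives
$$\sum_{l=0}^m\nu(l)(m-l)\ge\sum_{v\in V}\big(m-|i(v)|\big)\ge\Big(\frac32-o(1)\Big)m^2.$$
Hence $\sum_{l=0}^m(3-\nu(l))(m-l)=o(m^2)$. It follows that $\nu(l)=3$ for all but $o(m)$ values $l\in[1,m]$. Call these values \emph{good}.

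Choose $1\le q\le K/2$ with $qb\equiv\pm1\pmod K$, and put $c_l:=K\|ql/K\|$. If $|i(v)|=l$, then $v_1\equiv\pm c_l\pmod K$. Since $N<3K/2$, the only candidates for $v_1$ are
$$c_l,\qquad K-c_l,\qquad K+c_l.$$
For good $l$ all three belong to $A$, and so $c_l\le N-K$.

Every positive integer $l\le m/2$ is a difference of two good values. Therefore $\|ql/K\|\le\rho:=2(N-K)/K=o(1)$ for all such $l$. As $\rho<1/4$, induction on $l$ shows that $ql/K\le\rho$ for $l\le m/2$. Thus $qm=o(N)$, that is, $q=o(n)$. Consequently $c_l=ql$ for all $l\le m$. The good values account for $3m-o(m)$ elements of $A$, which proves the theorem.
\end{proof}

To reach the bound $\sqrt{6N}$ itself, we now make use of the $o(n)$ exceptional elements.

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Suppose that for arbitrarily large $N$ there is a set $A\subset[1,N]$ of size $n=\lceil\sqrt{6N}\rceil$ with $\ell(A)<N$. Take $q,K,m$ from Theorem \ref{thm:stable}, and define
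$$G_0:=A\cap\{qi:1\le i\le2n\},\qquad G_1:=A\cap\{K+qi:|i|\le2n\}.$$
These sets are disjoint because $qn=o(N)$. Put $G:=G_0\cup G_1$ and $E:=A\setminus G$, so that $|E|=o(n)$.

\emph{Coordinates.} Let $k_0:=\lfloor|G_1|/2\rfloor$, and let $K'$ be the $(k_0+1)$st smallest element of $G_1$. By Theorem \ref{thm:stable}, $(K'-K)/q=o(n)$. Also $K'\le N$, and $K'$ is coprime to $q$. Write each $a\in A$ as
$$a=qi_a+K'j_a,\qquad i_a,j_a\in\Z,\quad|i_a|\le K'/2.$$
On $G_0$ we have $j_a=0$ and $1\le i_a\le2n$. On $G_1$ we have $j_a=1$ and $|i_a|\le3n$. If $|i_a|<n$, then $qi_a=o(N)$, which forces $j_a\in\{0,1\}$ and $a\in G$. Hence $|i_a|\ge n$ on $E$.

On $G$, the quantity $|i_a|$ vanishes once and takes every other value at most three times. By \eqref{eqn:moment},
\begin{equation}\label{eqn:T}
T:=\sum_{a\in G}|i_a|\ge\frac{|G|^2+|G|-2}{6}\ge N+\frac n7-\frac{n|E|}2.
\end{equation}
In particular $T\ge(1-o(1))N$.

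\emph{The exceptional elements.} We choose $E'\subset E$ and put $X:=\sum_{a\in E'}|i_a|$. If $\sum_{a\in E}|i_a|\le N$, take $E':=E$, so that $X\ge n|E|$. Otherwise take $E'$ with $N/2\le X\le N$, which is possible as $|i_a|\le N/2$. In both cases \eqref{eqn:T} gives
\begin{equation}\label{eqn:TX}
T+X/2\ge N+n/7.
\end{equation}
Since $|j_a|\le2+q|i_a|/K'$, the sum $s:=\sum_{a\in E'}|j_a|$ is at most $2|E'|+qX/K'$. Therefore
\begin{equation}\label{eqn:s}
s=o(n)\qquad\text{and}\qquad s\le3X/n.
\end{equation}

\emph{Subset sums of $G$.} The values $i_a$ on $G_0$ include all but $o(n)$ elements of $[1,m]$. Let $T_0$ be their sum. By Lemma \ref{lem:dense} and \eqref{eqn:extend}, their subset sums contain an interval $[o(n),T_0-o(n)]$, of length $\gg n^2$.

Let $\mu_k$ and $M_k$ be the smallest and largest values of $\sum_{a\in B}i_a$ over $k$-element sets $B\subset G_1$. By the choice of $K'$,
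$$M_{k_0}-\mu_{k_0}=\sum_{a\in G_1}|i_a|=T-T_0.$$
Exchanging one element at a time leads from $\mu_k$ to $M_k$ in steps of size at most $6n$. So $qi+K'k\in\Sigma(G)$ for every integer $i$ in $[\mu_k+o(n),M_k+T_0-o(n)]$.

Let $|k-k_0|\le s$. Up to sign, each of $\mu_k-\mu_{k_0}$ and $M_k-M_{k_0}$ is a sum of at most $s$ values $i_a$, taken from elements within $s+1$ places of $K'$ in $G_1$. These values are $o(n)$, because $s=o(n)$ and the $i_a$ on $G_1$ fill all but $o(n)$ of $[-m/2,m/2]$. By \eqref{eqn:s}, both differences are $o(X)$; they vanish if $X=0$. Hence there is one interval $I$, of length $T-o(n)-o(X)$, such that
\begin{equation}\label{eqn:I}
qi+K'k\in\Sigma(G)\qquad\text{for all }i\in I\text{ and }|k-k_0|\le s.
\end{equation}

\emph{Conclusion.} For $F\subset E'$ write $i(F):=\sum_{a\in F}i_a$ and $j(F):=\sum_{a\in F}j_a$. Using \eqref{eqn:I} with $k=k_0-j(F)$ and adding the elements of $F$, we get
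$$K'k_0+qi\in\Sigma(A)\qquad\text{for all }i\in I+i(F).$$
Start from $F=\{a\in E':i_a<0\}$ and change the membership of each element of $E'$ in turn. Then $i(F)$ increases by $X$ in total. Each step is at most $N/2$, which is less than the length of $I$. So the intervals $I+i(F)$ cover an interval of length $T+X-o(X)-o(n)$. By \eqref{eqn:TX} this is at least $N$, contradicting $\ell(A)<N$.
\end{proof}

\section{Proof of Theorem \ref{thm:infinite}}\label{sec:infinite}

Write $A=\{a_1<a_2<\dots\}$. Since $A(a_{k+1}-1)=k$, the hypothesis gives
\begin{equation}\label{eqn:growth}
a_{k+1}\le\frac{k^2}2+O(k).
\end{equation}

\noindent{\bf Case 1}: $A$ has positive upper density. There is then a largest integer dividing all but finitely many elements of $A$. We delete the exceptions and divide by this integer. This preserves the hypothesis, with a new $C$, and the upper density stays positive. So we may assume that each prime fails to divide infinitely many elements.

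Fix $0<\delta<1$ with $A(N)\ge\delta N$ for infinitely many $N$, and put $M:=\lfloor2/\delta\rfloor!$. The residues modulo $M$ that occur infinitely often in $A$ generate $\Z/M\Z$. Hence there is a finite set $F\subset A$ whose subset sums cover all residues modulo $M$.

Put $\sigma_k:=a_1+\dots+a_k$ and $\Delta_k:=\sigma_k-k(k+1)/2$. The sequence $a_k-k$ is nonnegative and nondecreasing. If it is bounded, then $A$ contains all large integers and we are done. Otherwise $\Delta_k$ is nondecreasing and $\Delta_k/k\to\infty$. By \eqref{eqn:growth}, we then have $a_{k+1}\le\sigma_k-\Delta_k/2$ for all large $k$. It therefore suffices to find an arbitrarily large $n$ and an integer $X$ such that
\begin{equation}\label{eqn:seed}
[X,\sigma_n-X]\subset\Sigma(\{a_1,\dots,a_n\}),\qquad 0\le X\le\Delta_n/4.
\end{equation}
Indeed, \eqref{eqn:extend} then applies to $a_{n+1},a_{n+2},\dots$ in turn, and $\Sigma(A)\supset[X,\infty)$.

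Take a large $N$ with $n:=A(N)\ge\delta N$. First suppose that $\Delta_n\ge n^2/1000$. Apply Theorem \ref{thm:structure} to $\{a_1,\dots,a_n\}\setminus F$. Since $\sigma_n=O(n^2)$, we have $r=1$. Since $d|V|\le N$, we have $d\le2/\delta$, so $d$ divides $M$. Also $d\,\sigma(V)=\sigma_n-o(n^2)$. By fullness, $d\cdot\Sigma(V)$ contains all multiples of $d$ in an interval $[o(n^2),\sigma_n-o(n^2)]$. Adding $\Sigma(F)$ gives \eqref{eqn:seed} with $X=o(n^2)$.

Now suppose that $\Delta_n<n^2/1000$. If $A$ misses exactly $t$ elements of $[1,n]$, then $a_k-k\ge t$ for $n-t<k\le n$. So $t^2\le\Delta_n$, and $t\le n/31$. By Lemma \ref{lem:dense}, the set $B:=A\cap[1,n]$ satisfies $[n,\sigma(B)-n]\subset\Sigma(B)$. This interval is longer than $N$, so we can adjoin the remaining elements up to $N$ by \eqref{eqn:extend}. We obtain \eqref{eqn:seed} with $X=n$.

\noindent{\bf Case 2}: $A$ has density zero. Here we only use that $a_k=O(k^2)$. The partition and the compactness argument below follow Bergelson and Simmons \cite{BS}.

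Split $A$ into $B_1,\dots,B_5$ according to the index $k$ modulo $5$. Each part $B=\{b_1<b_2<\dots\}$ satisfies $b_k/k\to\infty$ and $b_k=O(k^2)$.

\begin{lemma}\label{lem:parts}
Every such set $B$ has the following properties.
\begin{enumerate}
\item For each $d\ge1$, the infinite set $\Sigma(B)\cap d\Z$ has bounded gaps.
\item For each irrational $\alpha$, we have $\sum_{b\in B}\|b\alpha\|=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Cut $B$ into blocks of $d$ consecutive terms. The $k$th block has a nonempty subset whose sum $s_k$ is divisible by $d$. We have $s_k/k\to\infty$ and $s_k=O(k^2)$. So there is $g$ with $s_{k+1}\le s_1+\dots+s_k+g$ for all $k\ge0$. By induction, the sums of subsequences of $s_1,\dots,s_k$ have gaps at most $g$.

(2) Let $q$ be a large denominator of a convergent of $\alpha$. Then $\|x\alpha\|\ge1/(2q)$ for all integers $0<x<q$. So the points $b\alpha$ with $b\in B$, $b<q$, are $1/(2q)$-separated in $\T$. There are at least $c\sqrt q$ of them, even after any fixed initial segment of $B$ is removed, where $c>0$ depends only on $B$. Their distances from $0$ add up to $\gg c^2$. Thus the tails of the series do not tend to zero.
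\end{proof}

By part (1), the sets $\Sigma(B_1),\Sigma(B_2),\Sigma(B_3)$ have positive lower density. Lemma \ref{lem:bohr} gives $\theta\in\T^s$ and $\rho>0$ such that every finite subset of
$$\mathcal B:=\{h\in\Z:\ \|h\theta_j\|<\rho\text{ for }1\le j\le s\}$$
has a translate in $\Sigma(B_1\cup B_2\cup B_3)$.

Let $H_k$ be the closure in $\T^s$ of $\{x\theta:x\in\Sigma(B_4\cap[k,\infty))\}$, and let $H:=\bigcap_kH_k$. Two points of $H$ can be approximated using disjoint subsets of any tail of $B_4$. So $H$ is closed under addition. A nonempty closed subsemigroup of a compact group is a subgroup, so $H$ is a closed subgroup.

Suppose that $\chi\in\Z^s$ annihilates $H$, and put $\alpha:=\chi\cdot\theta$. By compactness there is $k$ such that $\|x\alpha\|<1/4$ for all $x\in\Sigma(B_4\cap[k,\infty))$. Represent each $b\alpha$ from this tail in $(-1/4,1/4)$. Adding the positive representatives one at a time shows that their sum is at most $1/4$, and the negative ones are treated in the same way. By Lemma \ref{lem:parts}(2), $\alpha$ is rational.

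The annihilator of $H$ is finitely generated. So there is one $d\ge1$ with $\chi\cdot d\theta=0$ for all $\chi$ in it, and by duality $d\theta\in H$. By compactness again, there is a finite set $Y\subset\Sigma(B_4)$ such that every point of $H$ is at distance less than $\rho$, in each coordinate, from some $y\theta$ with $y\in Y$. It follows that $d\Z\subset Y+\mathcal B$.

Consequently $\Sigma(B_1\cup\dots\cup B_4)$ contains arbitrarily long progressions of difference $d$. Take one which is longer than all gaps of $\Sigma(B_5)\cap d\Z$. Its sum with that set is an infinite progression in $\Sigma(A)$. This completes the proof of Theorem \ref{thm:infinite}.

\appendix

\section{Proof of Lemma \ref{lem:dense}}\label{app:dense}

Let $B_0:=B\cap[1,10t]$. Each $x\in[2t+3,18t-1]$ is the sum of each of at least $t+1$ disjoint pairs of distinct elements of $[1,10t]$. One of these pairs lies in $B_0$. So $\Sigma(B_0)$ contains this interval, which has $16t-3\ge11t+1$ elements.

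Adjoin the other elements of $B$ in increasing order. The first is at most $11t+1$. Each later one exceeds its predecessor by at most $t+1$, while each step lengthens the interval by more than $10t$. So no gap appears, and $\Sigma(B)\supset[5t,\sigma(B)-\sigma(B_0)]$.

Since $m\ge21t$, at least $10t$ elements of $B$ exceed $10t$, and so $\sigma(B_0)\le\sigma(B)/2$. The lemma follows because $\Sigma(B)$ is symmetric about $\sigma(B)/2$.

\section{Tools from number theory and additive combinatorics}

\subsection{Minkowski's theorem}
If $Q$ is a positive definite form on $\R^r$ with $Q(s)\ge\lambda>0$ for all nonzero $s\in\Z^r$, then Minkowski's convex body theorem gives
\begin{equation}\label{eqn:mink}
\det Q\gg_r\lambda^r.
\end{equation}

\subsection{Small fractional parts}
Let $p,q$ be coprime, with $1\le q\le N$ and $|q\theta-p|\le1/q$. As $a$ runs over $q$ consecutive integers, the points $a\theta$ are within $1/q$ of the $q$ distinct points of a translate of $q^{-1}\Z/\Z$. Cutting $[1,N]$ into such blocks, we obtain for $0\le Y\le1/2$
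\begin{equation}\label{eqn:count}
|\{a\in[1,N]:\ \|a\theta\|\le Y\}|=2NY+O(qY+N/q).
\end{equation}

\subsection{Bohr sets in triple sums}
The following is a form of Bogolyubov's argument, in the three-set version used by Freiman, Halberstam and Ruzsa \cite{FHR}.

\begin{lemma}\label{lem:bohr}
Let $X_1,X_2,X_3$ be sets of nonnegative integers of positive lower density. There are $s\ge1$, $\theta\in\T^s$ and $\rho>0$ such that every finite subset of $\{h\in\Z:\max_j\|h\theta_j\|<\rho\}$ has a translate in $X_1+X_2+X_3$.
\end{lemma}

\begin{proof}
Let $f_i$ be the indicator of $X_i\cap[0,M)$ in $\Z/5M\Z$. For large $M$, each $f_i$ has mean at least some fixed $\alpha>0$. Normalize convolutions and Fourier coefficients by averages. Then $f:=f_1*f_2*f_3$ satisfies $f(x_0)\ge\alpha^3$ for some $x_0\in[0,3M)$.

Let $\Gamma:=\{\xi:|\hat f_1(\xi)|\ge\alpha^3/8\}$. Parseval's identity gives $|\Gamma|\le64\alpha^{-6}$ and $\sum_\xi|\hat f_2(\xi)\hat f_3(\xi)|\le1$. Hence
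$$|f(x_0+h)-f(x_0)|\le2\pi\max_{\xi\in\Gamma}\Big\|\frac{h\xi}{5M}\Big\|+\frac{\alpha^3}4.$$
If the maximum is less than $\rho:=\alpha^3/16$, then $f(x_0+h)>0$. If also $|h|\le M$, this means that $x_0+h\in X_1+X_2+X_3$ as an integer. Now let $M\to\infty$ along a sequence on which $s=|\Gamma|$ is constant and the tuple $(\xi/5M)_{\xi\in\Gamma}$ converges to some $\theta\in\T^s$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} V. Bergelson and D. Simmons, \emph{New examples of complete sets, with connections to a Diophantine theorem of Furstenberg}, Acta Arith. 177 (2017).

\bibitem{Bl} T. F. Bloom, \emph{Erd\H{o}s problems}, \url{https://www.erdosproblems.com}.

\bibitem{Ch} Y.-G. Chen, \emph{On subset sums of a fixed set}, Acta Arith. 106 (2003).

\bibitem{CFP1} D. Conlon, J. Fox and H. T. Pham, \emph{Subset sums, completeness and colorings}, arXiv preprint (2021).

\bibitem{CFP2} D. Conlon, J. Fox and H. T. Pham, \emph{Homogeneous structures in subset sums and non-averaging sets}, arXiv preprint (2023).

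\bibitem{DF} J.-M. Deshouillers and G. A. Freiman, \emph{When subset-sums do not cover all the residues modulo $p$}, J. Number Theory 104 (2004).

\bibitem{E} P. Erd\H{o}s, \emph{On the representation of large integers as sums of distinct summands taken from a fixed set}, Acta Arith. 7 (1962).

\bibitem{EG} P. Erd\H{o}s and R. L. Graham, \emph{Old and new problems and results in combinatorial number theory}, L'Enseignement Math\'ematique, Geneva, 1980.

\bibitem{ES} P. Erd\H{o}s and A. S\'ark\"ozy, \emph{Arithmetic progressions in subset sums}, Discrete Math. 102 (1992).

\bibitem{Fo} J. Folkman, \emph{On the representation of integers as sums of distinct terms from a fixed sequence}, Canad. J. Math. 18 (1966).

\bibitem{Fr} G. A. Freiman, \emph{New analytical results in subset-sum problem}, Discrete Math. 114 (1993).

\bibitem{FHR} G. A. Freiman, H. Halberstam and I. Z. Ruzsa, \emph{Integer sum sets containing long arithmetic progressions}, J. London Math. Soc. 46 (1992).

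\bibitem{Ha} G. Hal\'asz, \emph{Estimates for the concentration function of combinatorial number theory and probability}, Period. Math. Hungar. 8 (1977).

\bibitem{H} N. Hegyv\'ari, \emph{On the representation of integers as sums of distinct terms from a fixed set}, Acta Arith. 92 (2000).

\bibitem{LS} T. \L uczak and T. Schoen, \emph{On the maximal density of sum-free sets}, Acta Arith. 95 (2000).

\bibitem{Ng} H. H. Nguyen, \emph{A new approach to an old problem of Erd\H{o}s and Moser}, J. Combin. Theory Ser. A 119 (2012); arXiv:1112.0755.

\bibitem{NSV} H. H. Nguyen, E. Szemer\'edi and V. H. Vu, \emph{Subset sums modulo a prime}, Acta Arith. 131 (2008).

\bibitem{PZ} H. T. Pham and D. Zakharov, \emph{Sharp bound for the Erd\H{o}s--Straus non-averaging set problem}, arXiv preprint (2024).

\bibitem{Sa} A. S\'ark\"ozy, \emph{Finite addition theorems, II}, J. Number Theory 48 (1994).

\bibitem{SV1} E. Szemer\'edi and V. H. Vu, \emph{Finite and infinite arithmetic progressions in sumsets}, Ann. of Math. 163 (2006).

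\bibitem{SV2} E. Szemer\'edi and V. H. Vu, \emph{Long arithmetic progressions in sumsets: thresholds and bounds}, J. Amer. Math. Soc. 19 (2006).

\end{thebibliography}

\end{document}
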